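\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[parfill]{parskip}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{constr}[thm]{Construction}
\newtheorem{quest}[thm]{Question}
\numberwithin{equation}{section}

\renewcommand{\epsilon}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Ann}{\mathbb{A}}
\newcommand{\sH}{\mathsf{H}}
\newcommand{\sV}{\mathsf{V}}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\intr}{\operatorname{int}}

\begin{document}

\title[Sections for generic conservative flows]{Global surfaces of section for generic conservative flows in dimension three}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that on any closed oriented 3-manifold, a $C^1$-open and dense set of nowhere vanishing volume-preserving vector fields admit a global surface of section with exactly two boundary components. The same holds on generic energy levels of $C^2$-generic Hamiltonian systems with two degrees of freedom. No contact, stability or hyperbolicity assumption is made. The proof combines Tsang's two-orbit construction for pseudo-Anosov flows with a new perturbation lemma, which produces shadowing at a single small scale.
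\end{abstract}

\maketitle

\section{Introduction}

Poincar\'e and Birkhoff \cite{Bir17} introduced surfaces of section in order to turn a Hamiltonian system with two degrees of freedom into an area-preserving map of a surface. It is natural to ask whether this reduction is available for a typical system, or for a typical volume-preserving flow without zeros on a 3-manifold.

The known answers require additional structure. Fried \cite{Fri83} built Birkhoff sections for transitive Anosov flows. Tsang \cite{Tsa22} proved that for these flows, and for all transitive pseudo-Anosov flows, two boundary components are enough. In the absence of hyperbolicity, the main result is the following.

\begin{thm}[\cite{CM22}, \cite{CDHR24}]
On a closed 3-manifold, the Reeb flow of a $C^\infty$-generic contact form has a Birkhoff section.
\end{thm}

Colin, Hryniewicz and Rechtman \cite{CHR25} showed that the section can be taken to be embedded. Cardona and Rechtman \cite{CR22} extended generic existence to stable Hamiltonian structures; see also \cite{CEP26}. These results rest on broken book decompositions \cite{CDR23}, hence on holomorphic curves, and they give no bound on the number of boundary components. To our knowledge, generic existence for arbitrary energy levels and arbitrary volume-preserving flows has remained open, even in the $C^1$ topology on vector fields.

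We settle the problem in that topology, with the optimal number of boundary components. Throughout, 3-manifolds are closed, connected and oriented.

\begin{thm} \label{thm:volume}
Let $M$ be a 3-manifold with a smooth volume form. The space of nowhere vanishing volume-preserving $C^1$ vector fields on $M$ has a $C^1$-open and dense subset whose elements admit a global surface of section with exactly two boundary components, one positive and one negative. The same is true in the space of smooth such vector fields with the $C^1$ topology.
\end{thm}

\begin{thm} \label{thm:hamiltonian}
A global surface of section with exactly two boundary components exists for the following flows.
\begin{enumerate}
\item The flow of a Hamiltonian $H$ on each component of $H^{-1}(e)$. Here $H$ lies in a residual subset of $C^2(W)$, where $W$ is any closed symplectic 4-manifold, and $e$ lies in an open and dense subset of $\R$ depending on $H$.
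\item The Reeb flows of a $C^2$-open and dense set of the contact forms defining any given cooriented contact structure on a 3-manifold.
\end{enumerate}
\end{thm}

Both follow from Theorem \ref{thm:main}, which applies to any closed regular energy level in any symplectic 4-manifold.

\subsection{Sharpness}

Genericity cannot be dropped from Theorem \ref{thm:volume}, since $S^3$ carries a nowhere vanishing volume-preserving $C^1$ vector field with no closed orbits \cite{Kup96}.

The number two cannot be lowered. By work of Marty \cite{Mar21,Mar23}, an Anosov flow that has a Birkhoff section with at most one boundary component is $\R$-covered. There are volume-preserving Anosov flows which are not $\R$-covered \cite{BL94,Asa08}, and they form a $C^1$-open set by structural stability.

Finally, no bound on the number of boundary components holds generically in the $C^\infty$ topology; see Proposition \ref{prop:KAM}. We do not decide whether sections with an unrestricted number of boundary components are $C^\infty$-generic.

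\subsection{Method of construction}

The plan comes from \cite{Tsa22}. Tsang first picks transverse surfaces that meet every orbit, without requiring their boundaries to be orbits. The unwanted boundary is a collection of edges of a veering triangulation. After many cancelling pairs of edges are added, this collection can be strung into two cyclic sequences. Each sequence determines one long closed orbit, together with a helicoid that joins the orbit to the edges. In this way two orbits absorb all of the unwanted boundary.

We take many copies of an immersed transverse disc that meets every orbit, and cut their boundaries into edges of size at most a small number $s$. After adding cancelling pairs, we insert these edges as jumps into two closed pseudo-orbits that otherwise consist of the same arcs. Two closed orbits shadow these pseudo-orbits, and ribbons between the two orbits take the place of the helicoids. Shadowing creates errors, but the discs outweigh them by a factor of order $1/s$.

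\subsection{Shadowing at one scale}

A general flow has no veering triangulation, and may have no closed orbits. The connecting lemma for pseudo-orbits \cite{BC04} does not help here, because it takes shortcuts, which would discard the edges. The new ingredient is Proposition \ref{prop:shadow}. It gives one $C^1$-small perturbation that shadows \emph{all} sufficiently fine closed pseudo-orbits to within $O(s)$, provided that they avoid a certain thin set.

Several ideas in its proof are borrowed. The perturbation consists of rapidly oscillating shears, as in the anti-integrable limit of Aubry and Abramovici \cite{AA90}. The shears are spread along long flow boxes, as in Pugh's closing lemma \cite{Pug67}. The boxes are arranged like the topological towers of Bonatti and Crovisier \cite{BC04}. Closed orbits are detected by a version of the covering relations of \cite{ZG04}.

\subsection{Outline of the paper}

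Section \ref{sec:background} reduces the problem to the construction of a 2-chain. Section \ref{sec:shears} treats a planar model of the perturbation, and Section \ref{sec:shadow} proves the shadowing result. Section \ref{sec:pseudo} constructs evenly distributed pseudo-orbits that avoid the thin set. Section \ref{sec:sections} proves the theorems, and Section \ref{sec:questions} collects some questions.

{\bf Notational conventions.}
\begin{itemize}
\item Objects are smooth unless stated otherwise. Transverse surfaces are cooriented by the flow.
\item From Section \ref{sec:shadow} on, $s>0$ is chosen small after all other constants. A large integer $n$ is chosen after $s$. The constants in $O(\cdot)$ are independent of $s$ and $n$.
\item Intersections of an orbit with a set are counted by the times at which they occur.
\end{itemize}

\section{Background} \label{sec:background}

\subsection{Hamiltonian structures}

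A \emph{framed Hamiltonian structure} on $M$ consists of a closed 2-form $\omega$ and a 1-form $\lambda$ such that $\vol=\lambda\wedge\omega$ is a positive volume form. It determines a vector field $X$ by $\iota_X\omega=0$ and $\lambda(X)=1$. The flow $\phi^t$ of $X$ preserves $\vol$, and its holonomy maps between transverse surfaces preserve the area form $\omega$.

For a $C^1$-small function $h$, put $\omega_h=\omega+d(h\lambda)$, and let $X_h$ be the vector field of $(\omega_h,\lambda)$. Thus
\begin{equation} \label{eq:Xh}
\iota_{X_h}\omega=dh-dh(X_h)\lambda-h\,\iota_{X_h}d\lambda .
\end{equation}
If $h$ is $C^2$-small, then $X_h$ is $C^1$-close to $X$. The form $\omega_h$ is the one induced on the graph of $h$ by the symplectic form $\omega+d(u\lambda)$, defined near $\{u=0\}$ in $\R\times M$.

We use the following standard consequence of the Kupka--Smale theorem for Hamiltonian systems and Moser's invariant curve theorem.

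\begin{prop}[\cite{Rob70}, \cite{Mos62}] \label{prop:KS}
There are arbitrarily $C^\infty$-small $h$ such that:
\begin{enumerate}
\item no linearized return map of a closed orbit of $X_h$ has a root of unity as an eigenvalue;
\item the return map of each elliptic closed orbit of $X_h$ has arbitrarily small invariant discs with $C^1$ boundary around its fixed point.
\end{enumerate}
\end{prop}

\subsection{Global surfaces of section}

\begin{defn}
A \emph{global surface of section} is a compact connected embedded $C^1$ surface whose boundary consists of closed orbits, whose interior is transverse to the flow, and which meets every orbit segment of some fixed length. A boundary component is \emph{positive} or \emph{negative} according to whether or not its boundary orientation is the flow direction.
\end{defn}

A global surface of section is in particular a Birkhoff section.

Let $\gamma_+\ne\gamma_-$ be closed orbits of a nowhere vanishing vector field $Y$. Let $\widehat M$ be the compact manifold obtained by replacing each of them with its circle bundle of normal directions. We call the circle fibers \emph{meridians}. The field $Y$ lifts to a field $\widehat Y$ on $\widehat M$, whose flow maps meridians to meridians, preserving their orientations.

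\begin{defn}
We call $(\gamma_+,\gamma_-)$ a \emph{fibered pair} if $\widehat M$ carries a closed 1-form $\theta$ with integer periods such that $\theta(\widehat Y)>0$, and $\theta$ restricts to each meridian of $\gamma_\pm$ as a nowhere vanishing form with integral $\pm1$.
\end{defn}

The next lemma is well known; compare \cite{Fri82,Hry20,CDHR24}.

\begin{lemma} \label{lemma:open}
A fibered pair bounds a global surface of section with one positive and one negative boundary component. If neither linearized return map has eigenvalue $1$, then every $C^1$ vector field that is $C^1$-close to $Y$ also has such a section.
\end{lemma}

\begin{proof}
The form $\theta$ defines a fibration $\widehat M\to\R/\mathbb Z$. The fibers are connected, since $[\theta]$ is primitive. A fiber is transverse to $\widehat Y$ and to $\partial\widehat M$, meets all long orbit segments, and meets each meridian once and transversely. So its image in $M$ is the required embedded surface.

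A nearby field $Y'$ has closed orbits that are $C^2$-close to $\gamma_\pm$. A diffeomorphism $C^2$-close to the identity carries them to $\gamma_\pm$, so we may assume that $Y'$ is tangent to $\gamma_\pm$. Then $Y'$ lifts to a continuous field that is $C^0$-close to $\widehat Y$. The form $\theta$ is positive on this lift, and the same surface works.
\end{proof}

\subsection{Broken chains}

We need a homological substitute for the broken transverse surfaces of \cite{Tsa22}, in which pieces with the wrong orientation are allowed.

\begin{defn}
Fix a compact immersed surface transverse to $Y$. A \emph{ribbon} is the surface swept out by an embedded arc in this surface as it flows to another such arc. A \emph{broken chain} is an integer 2-chain which is a finite sum of ribbons and of a chain of bounded multiplicity in the transverse surface.
\end{defn}

Almost every orbit segment misses the ribbons, and has a well-defined intersection number with a broken chain. The following is a form of the Schwartzman--Fried criterion \cite{Sch57,Fri82}.

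\begin{lemma} \label{lemma:criterion}
Let $S$ be a broken chain with $\partial S=\gamma_+-\gamma_-$. Suppose that for some $T>0$, almost every orbit segment of length $T$ has positive intersection number with $S$. Then $(\gamma_+,\gamma_-)$ is a fibered pair.
\end{lemma}

\begin{proof}
Intersection with $S$ defines a class in $H^1(\widehat M;\mathbb Z)$ that takes the value $\pm1$ on the meridians of $\gamma_\pm$. Represent it by a closed form $\theta$ that vanishes nowhere on the meridians. For $x$ outside $S$, let $g(x)=\int_c\theta-c\cdot S$, where $c$ is any path to $x$ from a base point in the complement of $\gamma_\pm$.

We claim that $g$ is essentially bounded. It changes by a bounded amount along almost every orbit segment of length at most $1$. So by compactness, it suffices to bound $g$ on a small transverse disc centered at an arbitrary point off the fixed transverse surface. Such a disc meets $S$ only in ribbons, hence in finitely many regular arcs issuing from the center. Each circle about the center crosses each arc at most once, and some radius misses all of them. Any two points of the disc off $S$ are joined by a path made of two circular arcs and a piece of this radius. Such a path has bounded length in $\widehat M$ and boundedly many intersections with $S$. This proves the claim.

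Hence for large $k$, the integral of $\theta$ over almost every orbit segment of length $kT$ is at least $1$. By continuity this holds for all such segments in $\widehat M$. The average of the pullbacks of $\theta$ by the flow over $[0,kT]$ is then positive on $\widehat Y$. It is cohomologous to $\theta$, and it still vanishes nowhere on the meridians.
\end{proof}

\section{Shears and crossings} \label{sec:shears}

\subsection{Crossings}

Let $x,y$ be the coordinate functions on $\R^2$.

\begin{defn}
A continuous map $f:[-30,30]^2\to\R^2$ \emph{crosses} if there is an open set $U\subset(-30,30)^2$ such that:
\begin{enumerate}
\item $|x|<1$ and $|y\circ f|<1$ on $\overline U$;
\item the map $\Psi=(y,x\circ f)$ sends $\partial U$ outside $[-1,1]^2$, and $\deg(\Psi,U,0)\ne0$.
\end{enumerate}
\end{defn}

This is a $C^0$-open condition on $f$.

\begin{lemma} \label{lemma:cycle}
If the maps $f_k$, $k\in\mathbb Z/m$, all cross, then there are points $z_k\in(-1,1)^2$ with $f_k(z_k)=z_{k+1}$.
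\end{lemma}

\begin{proof}
For $\tau\in[0,1]$, consider the map $\prod_k\overline{U_k}\to\R^{2m}$ whose $k$th component is
\[
\Psi_k(z_k)-\tau\big(y(f_{k-1}(z_{k-1})),\,x(z_{k+1})\big).
\]
The subtracted vector lies in $(-1,1)^2$, so this map has no zeros on the boundary. For $\tau=0$ its degree is a product of nonzero integers. So it has a zero for $\tau=1$, and this zero is the required cycle.
\end{proof}

\subsection{Two shears}

Fix $p=10^{-6}$ and $q=10^{-3}$. For arbitrary phases $\vartheta,\vartheta'$, put
\begin{align*}
\sV(x,y)&=(x,\,y+f_p(x)), & f_p(x)&=10\cos(2\pi x/p+\vartheta),\\
\sH(x,y)&=(x+f_q(y),\,y), & f_q(y)&=10\cos(2\pi y/q+\vartheta').
\end{align*}
The periods are different so that the two shears cannot cancel. We say that a vector $v$ \emph{dominates} $v'$ if $|v|\ge10^3\max(1,|v'|)$.

\begin{lemma} \label{lemma:shears}
Let $A=\left(\begin{smallmatrix}a&b\\c&d\end{smallmatrix}\right)\in SL_2(\R)$ and $\mu=\max(|b|,|c|)$.
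\begin{enumerate}
\item $\sH\circ A\circ\sV$ crosses.
\item If the first row of $A$ dominates the second, then $A\circ\sV$ crosses.
\item If the first column of $A$ dominates the second, then $\sH\circ A$ crosses.
\item If $|a|>1+\mu$, then $A$ crosses.
\end{enumerate}
\end{lemma}

\begin{proof}
We begin with (1). Write $(x,y)$ for the position after $\sV$ has been applied, and put $(x',y')=A(x,y)$. Then
\[
\Psi=(\Psi_1,\Psi_2)=\big(y-f_p(x),\ x'+f_q(y')\big).
\]
We look for a parallelogram on which $|x|<1$, $|y'|<1$ and $|y|\le12$. We require $\Psi_1>1$ on one side and $\Psi_1<-1$ on the opposite side, and the same for $\Psi_2$ on the other two sides. The degree is then $\pm1$, and we can take $U$ to be the preimage of the interior under $\sV$.

There are two ways to obtain the condition on $\Psi_1$. We can bound the parallelogram by $y=\pm12$. Or we can \emph{pin} $x$, that is, confine it between two consecutive extrema of $f_p$ in $[-p,p]$. Pinning works provided that $|y|<9$ on the parallelogram. Likewise, for $\Psi_2$ we can use the sides $x'=\pm12$, or pin $y'$ inside $[-q,q]$ provided that $|x'|<9$.

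\emph{Case 1: $|a|>12(1+\mu)$.} Use $y=\pm12$ and $x'=\pm12$. Then $x=(x'-by)/a$ and $y'=(y+cx')/a$ have absolute value less than $1$.

\emph{Case 2: $|a|\le12(1+\mu)$, $\mu\ge2$ and $|d|\le\mu/20$.} Here $|a|\le18\mu$. If $|b|=\mu$, pin $x$ and use $x'=\pm12$. Then
\[
|y|=\frac{|x'-ax|}{|b|}\le6+18p,\qquad |y'|=\frac{|dx'-x|}{|b|}\le0.6+p.
\]
If $|c|=\mu$, use $y=\pm12$ and pin $y'$. Then
\[
|x'|=\frac{|ay'-y|}{|c|}\le6+18q,\qquad |x|=\frac{|y'-dy|}{|c|}\le0.6+q.
\]

\emph{Case 3: $|d|\ge q(1+\mu)$.} Pin both $x$ and $y'$. Then $y=(y'-cx)/d$ and $x'=(x+by')/d$ have absolute value at most $1$.

\emph{Case 4: none of the above.} Then $\mu<2$, $|a|\le36$ and $|d|<3q$. So $|bc|\ge0.89$, and $0.44<|b|<2$. Choose $x_0\in[-q,q]$ such that
\[
f_q\Big(\frac{d\cdot u-x_0}{b}\Big)=10\sin\frac{2\pi|d|u}{q|b|}\quad\text{for all }u\in\R.
\]
Put $\tau=\min\big(2,\frac{q|b|}{4|d|}\big)$, with $\tau=2$ if $d=0$. Pin $x$ within distance $p$ of $x_0$, and use the sides $x'=\pm\tau$. On these sides
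\[
\pm\Psi_2\ \ge\ \tau+10\sin\frac{2\pi|d|\tau}{q|b|}-\frac{20\pi p}{q|b|}\ \ge\ 2-0.15,
\]
because either $\tau=2$ and the sine is nonnegative, or the sine equals $1$. On the parallelogram we have $|x|\le2q$, $|y|\le(2+72q)/0.44<9$ and $|y'|\le q/4+2q/0.44<1$. This proves (1).

For (2), suppose that Case 1 does not hold. The norm $R\ge10^3$ of the first row is at most $12+13\mu$, so $R\le14\mu$. Hence $|c|,|d|\le0.014\mu$, and we are in Case 2 with $|b|=\mu$. Both there and in Case 1 the sides are $x'=\pm12$, and these work equally well when $f_q$ is replaced by $0$. Part (3) is symmetric, with $|c|=\mu$.

For (4), take the parallelogram $|y|,|x'|\le1+\eta$ with $\eta>0$ small, and use the formulas of Case 1.
\end{proof}

\section{From pseudo-orbits to closed orbits} \label{sec:shadow}

From now on we fix $(\omega,\lambda)$ such that $X$ has the two properties in Proposition \ref{prop:KS}. Choose a Riemannian metric for which $X$ is a unit normal to $\ker\lambda$ and $\omega$ is the area form of $\ker\lambda$. Fix $\epsilon>0$, and then $N\ge1$ with $40\pi/(pN)<\epsilon/2$.

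A closed orbit is \emph{short} if its period is at most $60N$. There are finitely many short orbits and countably many closed orbits.

\subsection{Gates}

\begin{defn}
Let $\Delta$ be a transverse disc with coordinates $z=(x,y)$ in which $\omega=dx\wedge dy$. Suppose that its \emph{tube} $\phi^{[-N,N]}(\Delta)$ is an embedded flow box, with coordinates $(t,x,y)$. Suppose also that there are functions $\beta^-(t),\beta^+(t)\ge0$ with integral $1$, supported in $(-N,0)$ and $(0,N)$ respectively, such that
\[
\beta^-|dy|^2\le2/N\quad\text{and}\quad\beta^+|dx|^2\le2/N
\]
on the tube. Then any closed disc in $\intr\Delta$ is called a \emph{gate}.
\end{defn}

\begin{lemma} \label{lemma:gate}
Let $z$ be a point of a transverse surface that does not lie on a short orbit. Then a neighborhood of $z$ in the surface can serve as $\Delta$.
\end{lemma}

\begin{proof}
For a covector $\xi$ at $z$ that annihilates $X$, let $|\xi|_t$ be the norm of its transport to $\phi^t(z)$. The flow preserves $\omega$, so the unit ball of each $|\cdot|_t$ has area $\pi$. Let $K_-$ and $K_+$ be the star-shaped sets of those $\xi$ for which the integral of $|\xi|_t^{-2}$ over $[-N,0]$, respectively $[0,N]$, is at least $1$. Computing in polar coordinates, each has area $\pi N$.

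Let $\alpha$ be the maximum of $|\eta_1\wedge\eta_2|$ on $K_-\times K_-$. For a maximizing pair, $K_-$ lies in the parallelogram $\{u_1\eta_1+u_2\eta_2:|u_i|\le1\}$. So $4\alpha\ge\pi N$. Let $m$ be the maximum of $|\xi\wedge\eta|$ on $K_+\times K_-$. Then $K_+$ lies in $\{\xi:|\xi\wedge\eta_i|\le m\}$, which has area $4m^2/\alpha$. Hence $m\ge\pi N/4$.

Divide a maximizing pair $(\xi,\eta)$ by $\sqrt m$ and adjust a sign. Then $\xi\wedge\eta=\omega$, and both integrals are at least $\pi N/4$. Choose area-preserving coordinates with $dx=\xi$ and $dy=\eta$ at $z$. Obtain $\beta^-$ and $\beta^+$ from $|\eta|_t^{-2}$ and $|\xi|_t^{-2}$ by cutting off near the ends of the intervals and normalizing. Since $4/\pi<2$, the inequalities hold on a thin tube.
\end{proof}

\begin{lemma} \label{lemma:tower}
Let $K\subset M$ be compact and disjoint from the short orbits. There are finitely many gates, with union $G$, such that:
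\begin{enumerate}
\item their tubes are disjoint from each other and from the short orbits;
\item every point of $K$ flows into $\intr G$ at a time in $(0,60N)$;
\item every orbit meets $\partial G$ at most twice.
\end{enumerate}
\end{lemma}

\begin{proof}
For any finite family of gates, a small perturbation of $\partial G$ achieves (3). Indeed, a generic $\partial G$ misses the countably many closed orbits. Triples of distinct points of the discs that lie on a common orbit form countably many surfaces in a 6-manifold. By multijet transversality, these generically miss the 3-manifold $(\partial G)^3$.

Cover $K$ by sets $\phi^{[-N,0]}(E_j)$, where $E_1,\dots,E_m$ are small closed transverse discs. We arrange that each $E_j$ lies in the interior of a disc $E_j^+$ which misses the short orbits, and for which $\phi^{[0,50N]}(E_j^+)$ is embedded. By induction on $j$, we add gates so that every point of $E_j$ flows into $\intr G$ at a time in $(0,50N)$. We keep the tubes over the gates disjoint, and restore (3) after each step. The other conditions are open, so they survive this perturbation.

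Let $E'\subset E_j$ be the compact set of points for which the existing gates do not suffice. For $z\in E'$, the segment $\phi^{(0,50N)}(z)$ meets $G$ only in $\partial G$, so at most twice. For each $i\in\{1,2,3\}$, one of the five times $3Nk$ with $5i-4\le k\le5i$ is therefore more than $2N$ away from these intersections. Call it $t_i(z)$. By Lemma \ref{lemma:gate}, $z$ has a neighborhood in $E_j^+$ whose image under each $\phi^{t_i(z)}$ can serve as $\Delta$, with tube disjoint from the existing tubes.

Cover $E'$ by the interiors of finitely many closed discs, each contained in one of these neighborhoods. Using a fine hexagonal pattern, we can color the discs by $1,2,3$ so that discs of the same color are disjoint. Move each disc of color $i$ by the corresponding $\phi^{t_i(z)}$. These are the new gates. Their tubes are disjoint, because different colors use disjoint time intervals in $\phi^{[0,50N]}(E_j^+)$.

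At the end, shrink each $\Delta$ to a small neighborhood of its gate.
\end{proof}

\subsection{Short orbits}

\begin{constr}
Around each short elliptic orbit, choose two small strictly nested invariant open solid tori, using Proposition \ref{prop:KS}. Let $M'$ be the complement of the larger tori, and $M''$ the complement of the smaller ones. Both sets are compact, connected and invariant, and $M'\subset\intr M''$.

Around each short hyperbolic orbit $\gamma$, choose an open neighborhood $\mathcal V_\gamma$ whose closure contains no other complete orbit. We take these closures to be disjoint and contained in $\intr M'$. Apply Lemma \ref{lemma:tower} to $K=M''\setminus\bigcup\mathcal V_\gamma$. From now on, $\Delta$ denotes the union of the discs around the gates.

On a disc transverse to each such $\gamma$, choose area-preserving coordinates in which the linearized return map is diagonal and expands the $x$-axis. Let $Q_\gamma$ be a small closed coordinate square centered at $\gamma$ and disjoint from the tubes. Put $Q=\bigcup Q_\gamma$.
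\end{constr}

A forward orbit in $M''$ either meets $K$ or converges to a short hyperbolic orbit. So it meets $\intr G\cup\intr Q$, and by compactness it does so in bounded time.

A \emph{leg} is a nontrivial orbit segment in $M''$, with ends in $G\cup Q$, whose interior misses $\intr G\cup\intr Q$. The legs form a compact family. The derivative of the holonomy along a leg is a matrix $A\in SL_2(\R)$. The \emph{models} of the leg are the maps $\sH\circ A\circ\sV$ with arbitrary phases, where $\sV$ is omitted if the leg starts in $Q$, and $\sH$ is omitted if it ends in $Q$.

\begin{lemma} \label{lemma:models}
If $Q$ is small enough, then every model of every leg crosses.
\end{lemma}

\begin{proof}
For legs from $G$ to $G$, this is Lemma \ref{lemma:shears}(1).

A leg can meet $K$ only during its last $60N$ units of time. Consider a leg with an end in $Q_\gamma$, and let $\mathcal V'$ be a very small neighborhood of $\gamma$. Since $\gamma$ is the only complete orbit in $\overline{\mathcal V_\gamma}$, the leg lies in $\mathcal V'$ apart from an initial and a final piece. The lengths of these pieces are bounded independently of $Q$. When $Q$ is small, such a piece also lies in $\mathcal V'$ if it is adjacent to an end in $Q$.

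Suppose that the leg runs from $G$ to $Q_\gamma$. Then $A=A_1A_0$, where $A_0$ is bounded and $A_1$ is a product of matrices close to the linearized return map. The number of factors tends to infinity as $Q$ shrinks. By invariance of cones, $A$ maps the unit disc to a very long, nearly horizontal ellipse. So the first row of $A$ dominates the second, and Lemma \ref{lemma:shears}(2) applies.

If the leg runs from $Q_\gamma$ to $G$, the same argument shows that the second row of $A^{-1}$ dominates the first. This is the hypothesis of Lemma \ref{lemma:shears}(3).

Finally, suppose that both ends are in $Q$, so that the leg stays in $\mathcal V'$. The return map $R$ satisfies $|z|_\infty<\max(|Rz|_\infty,|R^{-1}z|_\infty)$ for small $z\ne0$. So any intermediate return would lie in $\intr Q_\gamma$, and the leg makes a single turn. Now Lemma \ref{lemma:shears}(4) applies.
\end{proof}

We fix such a $Q$.

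\subsection{The perturbation}

\begin{constr}
Write $G=\{\rho\ge0\}$, where $\rho:\Delta\to\R$ has $0$ as a regular value. Let $\zeta(x,y)=\cos x+2\cos y$. For constants $w_0,\Lambda\ge1$, put
\[
r(z)=\frac{\rho(z)}{s}+\Lambda\,\zeta\Big(\frac{z}{\Lambda s}\Big),\qquad \chi(z)=\psi\Big(\frac{r(z)}{w_0}\Big).
\]
Here $\psi:\R\to[0,1]$ is a fixed function equal to $0$ on $(-\infty,-1]$ and to $1$ on $[1,\infty)$. Thus $\chi$ cuts off along a corrugated copy of $\partial G$. The corrugation will be used in Lemma \ref{lemma:sparse}.

Let $\Phi_p(u)=\frac{10p}{2\pi}\sin(2\pi u/p)$, and define $\Phi_q$ in the same way. On the tubes, put
\[
h=s^2\chi(z)\big(\beta^-(t)\Phi_q(y/s)-\beta^+(t)\Phi_p(x/s)\big).
\]
Extend $h$ by zero, and let $Y=X_h$.
\end{constr}

Let $C$ denote constants that depend on the gates but not on $w_0$, $\Lambda$ or $s$. We have $s|\nabla r|+s^2|\nabla^2r|\le C$, and hence $s|\nabla\chi|+s^2|\nabla^2\chi|\le C/w_0$. It follows that $|h|\le Cs^2$, that $|dh|\le Cs$, and that
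\[
|\nabla^2h|\le\beta^-|\Phi_q''|\,|dy|^2+\beta^+|\Phi_p''|\,|dx|^2+\frac{C}{w_0}+Cs\le\frac{40\pi}{pN}+\frac{C}{w_0}+Cs .
\]
We fix $w_0$ so large that $\|h\|_{C^2}<\epsilon$ for all small $s$.

By \eqref{eq:Xh} we have $|Y-X|\le Cs$. Since $dh(X)=O(s^2)$, the same equation shows that orbits of $Y$ in the tubes satisfy
\begin{equation} \label{eq:motion}
\frac{dx}{dt}=\partial_yh+O(s^2),\qquad\frac{dy}{dt}=-\partial_xh+O(s^2).
\end{equation}

\subsection{Shadowing}

A \emph{pseudo-orbit} is a continuous piecewise smooth curve with velocity $X+e$, where $e\in\ker\lambda$. Its \emph{slope} is $\sup|e|$. Lengths of orbits and pseudo-orbits are measured by $\lambda$.

\begin{prop} \label{prop:shadow}
There are $\kappa>0$ and $w>4$ such that the following holds for every $\Lambda\ge1$ and all small $s$. Let $\sigma$ be a closed pseudo-orbit in $M''$, of slope at most $\kappa s$, that misses the \emph{fringe}
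\[
Z=\{z\in\Delta:|r(z)|\le w\}.
\]
Then there is a closed orbit of $Y$, possibly traversed several times, and an identification of its parameter circle with that of $\sigma$, such that:
\begin{enumerate}
\item corresponding points are $O(s)$ apart;
\item an arc of length $T\ge1$ corresponds to an arc of length $T+O(sT)$;
\item the intersections of the two curves with $\{r>0\}$ correspond bijectively, and corresponding ones are less than $2s$ apart in the coordinates of $\Delta$.
\end{enumerate}
\end{prop}

\begin{proof}
Assume $\kappa\le1$. Cut $\sigma$ at its successive intersections $z_k$ with $\{r>w\}\cup Q$. Any compact subset of $\intr G$ lies in $\{r>w\}$ for small $s$. So the pieces have bounded length, and as $s\to0$ they are uniformly close to legs.

Consider the $Y$-orbits that start in the square $z_k+s[-30,30]^2$. By Gronwall's inequality, they follow the $k$th piece to within $Cs$, where $C$ is independent of $w$ and $\Lambda$. Since $\sigma$ misses $Z$, we have $r<-w$ wherever the interior of the piece meets $\Delta$. Since $s|\nabla r|\le C$, we can choose $w$ so large that these $Y$-orbits see:
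\begin{itemize}
\item $\chi=1$ in the half-tube after $z_k$, if $z_k\in\Delta$;
\item $\chi=1$ in the half-tube before $z_{k+1}$, if $z_{k+1}\in\Delta$;
\item $h$ identically zero everywhere else.
\end{itemize}

Let $F_k$ be the $Y$-holonomy along the piece, and put $f_k(v)=s^{-1}\big(F_k(z_k+sv)-z_{k+1}\big)$. By \eqref{eq:motion}, in these rescaled coordinates the first half-tube acts as $\sV+O(s)$, and the last acts as $\sH+O(s)$. The phases are determined by $z_k$ and $z_{k+1}$. In between we have the rescaled $X$-holonomy. Up to $O(s)$, this is its derivative at $z_k$ followed by a translation of size at most $C\kappa$.

So $f_k$ is within $C\kappa+o(1)$ of a model of a leg, uniformly on $[-30,30]^2$. The models form a compact family, and they all cross by Lemma \ref{lemma:models}. Hence if $\kappa$ is small enough, every $f_k$ crosses. Lemma \ref{lemma:cycle} now gives a closed $Y$-orbit through the squares $z_k+s(-1,1)^2$. Properties (1)--(3) follow piece by piece.
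\end{proof}

We fix $\kappa$ and $w$.

\section{Pseudo-orbits that avoid the fringe} \label{sec:pseudo}

By Poincar\'e recurrence, $\vol$ can be approximated by closed pseudo-orbits. These will usually hit the fringe, so we first reroute the volume around it. We also reroute it around one marked point, which will later let us tell closed orbits apart.

Choose $x_*\in\intr G\cap\intr M'$ whose orbit is not closed, is recurrent in both directions, and misses $\partial G$. Almost every point will do. Let $B_u$ be the closed disc of radius $us$ about $x_*$ in $\Delta$, and put
\[
\mathcal B=\partial G\cup\{x_*\},\qquad Z^+=\{|r|\le2w\}\cup B_{2w}.
\]
Every orbit meets $\mathcal B$ at most twice, and $Z^+$ lies within $O(s)$ of $\mathcal B$. Let $\delta=1/100$.

\subsection{Steering}

\begin{lemma} \label{lemma:sparse}
If $\Lambda$ is large enough, the following holds for small $s$. Let $z(u)=z_0+usv+O(s^2)$, $u\in[0,1]$, be a path in $\Delta$, where $|v|\ge\Lambda$ and $|v|=O(1)$. Then the set of $u$ with $z(u)\in Z^+$ has measure at most $\delta$.
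\end{lemma}

\begin{proof}
On every line, $\zeta$ is analytic and bounded. It is also nonconstant there, because its two terms have different amplitudes. So it agrees with an affine function only on a null set. By periodicity and compactness, the measure of the subset of a unit segment on which $\zeta$ is within $\eta$ of an affine function tends to $0$ with $\eta$. This is uniform in the segment and in the affine function.

Now $\rho(z(u))/s$ is affine in $u$ up to $O(s)$. So $|r(z(u))|\le2w$ forces $\zeta\big(z_0/(\Lambda s)+uv/\Lambda\big)$ to be within $3w/\Lambda$ of an affine function. The argument of $\zeta$ runs over a segment of length at least $1$. Hence these $u$ have measure at most $\delta/2$ when $\Lambda$ is large. The $u$ with $z(u)\in B_{2w}$ have measure at most $5w/\Lambda$.
\end{proof}

We fix such a $\Lambda$. For a tangent vector $v$ to $\Delta$, let $|v|_t$ be the norm of the component of $D\phi^t(v)$ normal to $X$.

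\begin{lemma} \label{lemma:steer}
There is $L\ge1$ with the following property. Let $o\in\mathcal B\cap M'$, and let $u\ge0$ satisfy $\phi^u(o)\in\mathcal B$. Then there are closed intervals $J_-\subset(-L,0)$ and $J_+\subset(u,u+L)$, vectors $v_\pm\in T_o\Delta$, and piecewise linear paths $v_\pm(t)$ in $T_o\Delta$, such that:
\begin{enumerate}
\item the orbit of $o$ misses $\mathcal B$ during $J_\pm$;
\item $v_\pm(t)$ equals $0$ before $J_\pm$ and $v_\pm$ after $J_\pm$, and $|v_\pm'(t)|_t\le\kappa/8$;
\item at each intersection of the orbit of $o$ with $\mathcal B$, the images of $v_\pm$ under the linearized holonomy have length at least $2\Lambda$ in the coordinates of $\Delta$;
\item if $o\in\partial M'$, then $v_\pm$ point strictly into $M'$.
\end{enumerate}
\end{lemma}

\begin{proof}
Take $L=4\ell$, with $\ell$ a large integer. The orbit meets $\mathcal B$ at most twice, so there are intervals $J_\pm$ of length $\ell$ satisfying (1).

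The unit ball of $|\cdot|_t$ has area $\pi$, and this norm changes by a bounded factor in unit time. So the vectors with $|v|_t\le\kappa/8$ throughout a given unit time interval form a symmetric convex set whose area is at least some uniform $c>0$. The endpoints of paths as in (2) include a Minkowski sum of $\ell$ such sets. This sum is symmetric and has area at least $c\ell$.

Holonomy preserves area, so the vectors that violate (3) have area at most $8\pi\Lambda^2$. We take $c\ell>8\pi\Lambda^2$. Then we can choose $v_\pm$ satisfying (3) and not tangent to $\partial M'$. A change of sign gives (4).
\end{proof}

\subsection{Exchanging orbits}

The idea is to pair each orbit segment that hits $Z^+$ with a nearby segment that does not. We then replace the two segments by two detours that interchange their futures.

\begin{prop} \label{prop:exchange}
For small $s$, there are a finite measure $\nu$ and a measurable section $e$ of $\ker\lambda$ with $|e|\le\kappa s/4$, such that:
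\begin{enumerate}
\item the 1-current $(X+e)\nu$ is closed;
\item the support of $\nu$ lies in $\intr M''$ and is disjoint from $Z\cup B_w$;
\item $\nu=\vol$ on $M'$ outside an $O(s)$-neighborhood of $\phi^{[-3L,3L]}(\mathcal B)$;
\item $\nu\le O(1)\vol$.
\end{enumerate}
\end{prop}

\begin{proof}
Call an intersection with $Z^+$ a \emph{hit}. By compactness, there is a neighborhood of $\mathcal B$ in $\Delta$ that every orbit segment of length $20L$ meets at most twice. For small $s$, it contains $Z^+$.

On each orbit in $M'$, take the union of the time intervals $[t-L,t+L]$ over all hits $t$. We call its components \emph{windows}. Each window contains one or two hits. Let $F\subset Z^+\cap M'$ be the set of first hits of windows. The window of $z\in F$ is $[-L,u(z)+L]$, where $u(z)\in[0,2L]$ is the time of its last hit.

We first choose steering data. Each $o\in\mathcal B\cap M'$ has a neighborhood whose points, for small $s$, can have hits during $[-5L,5L]$ only near the times at which the orbit of $o$ meets $\mathcal B$. So for $z\in F$ in this neighborhood, $u(z)$ is close to one of at most two values $u$ allowed in Lemma \ref{lemma:steer}. Shrink the neighborhood so that the data of that lemma remain valid on it, with $u(z)$, $\kappa/6$ and $\Lambda$ in place of $u$, $\kappa/8$ and $2\Lambda$. If $o\notin\partial M'$, we also take the neighborhood inside $M'$.

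Choose a square grid on $\Delta$, independent of $s$, such that each closed square meeting $\mathcal B\cap M'$ lies in one of these neighborhoods. This divides $F$ into finitely many \emph{classes}, at most two for each square, on each of which $J_\pm$ and $v_\pm(t)$ are fixed. A ball of radius $O(s)$ meets at most eight classes.

For $z\in F$ and $(a,b)\in[0,1]^2$, put $z'=z+sav_-+sbv_+$. By Lemma \ref{lemma:steer}(4), $z'\in M'$. Call $(a,b)$ \emph{good} if none of the points
\[
z+sav_-,\qquad z+sbv_+,\qquad z'
\]
has a hit during $[-5L,5L]$. Apply Lemma \ref{lemma:sparse} to each of these three points, at each of the at most two places where a hit can occur. We find that the good pairs have measure at least $1-6\delta$.

For a good pair and $t$ in the window of $z$, define two \emph{detours}
\[
\phi^t\big(z+sav_-(t)+sbv_+(t)\big),\qquad \phi^t\big(z'-sav_-(t)-sbv_+(t)\big).
\]
The first follows the orbits of $z$, $z+sav_-$ and $z'$ in turn. The second follows the orbits of $z'$, $z+sbv_+$ and $z$. The transitions take place during $J_\pm$, away from $\mathcal B$. The orbit of $z$ is used only before the first hit of its window or after the last one. So both detours miss $Z^+$. After reparametrization, they have slope at most $\kappa s/4$.

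The sum of the two detours, minus the orbit segments of $z$ and $z'$ over the same window, is a 1-cycle. Average this cycle over the good pairs, integrate over $z\in F$ with respect to area, and add the result to the closed current $X\vol|_{M'}$. We obtain a closed current. We must check that we have subtracted no more than was there.

The segments of the points $z$ sweep out the union of the windows exactly once. The segments of the points $z'$ lie in $M'$, and they are disjoint from that union because $z'$ has no hits during $[-5L,5L]$. For one class, the density of the distribution of $z'$ at a point $z_1\in\Delta$ is at most
\[
2\,\mathrm{Leb}\{(a,b):z_1-sav_--sbv_+\in Z^+\}\le2\delta,
\]
by Lemma \ref{lemma:sparse}. At most eight classes contribute at $z_1$. A point of $M$ lies on such segments for at most two positions of $z'$, because $z'$ is close to $\mathcal B$. So the segments of the points $z'$ have total density at most $32\delta<1$.

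The new current is therefore a nonnegative superposition of pieces of orbits and of detours. So it has the form $(X+e)\nu$ with $|e|\le\kappa s/4$. Property (2) holds because $Z\cup B_w$ lies in the interior of $Z^+$ in $\Delta$, and the detours stay within $O(s)$ of $M'$. Property (3) is immediate. For (4), fix a class and a pair $(a,b)$. Each detour formula is then a volume-preserving immersion in $(t,z)$ of bounded multiplicity.
\end{proof}

\subsection{Closed pseudo-orbits}

The next lemma is a standard fact about cycles directed by a cone field; compare \cite{Sul76}.

\begin{lemma} \label{lemma:curves}
Fix a small $s$. For an unbounded set of integers $n$, there are finite collections $\mathcal C_n$ of closed pseudo-orbits in $M''$, with repetitions allowed, that have slope at most $\kappa s/2$ and miss $Z\cup B_w$. They can be chosen so that $\frac1n$ times the length measure of $\mathcal C_n$ converges weakly to $\nu$.
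\end{lemma}

\begin{proof}
Regularize $(X+e)\nu$ by averaging its images under diffeomorphisms $C^1$-close to the identity. This gives a smooth divergence-free field $\varrho\cdot(X+e')$, with $\varrho\ge0$ and $|e'|\le\kappa s/3$. Its support satisfies Proposition \ref{prop:exchange}(2), and $\varrho\,\vol$ is as close to $\nu$ as we like.

The flow of this field preserves $\vol$. By the ergodic theorem, $\varrho\,\vol$ is an integral of limits of length measures of long orbit segments of this flow, each divided by its duration. By Poincar\'e recurrence, we may use segments in $\{\varrho>0\}$ that end arbitrarily close to their starting points. These can be closed up by arbitrarily $C^1$-small changes. Finally, approximate the integral by a finite sum with positive rational coefficients, and clear denominators.
\end{proof}

\section{Constructing global surfaces of section} \label{sec:sections}

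\subsection{A disc that meets every orbit}

Let $M^\circ=\intr M'\setminus\phi^{[-3L,3L]}(\mathcal B)$. This open set meets every orbit in $\intr M'$, and it contains each such orbit that misses $\mathcal B$.

\begin{lemma} \label{lemma:disc}
There is an immersed disc $D$ transverse to $X$, with an embedded closed collar $\Ann\subset M^\circ$ of its boundary, such that every orbit meets $D\setminus\Ann$ and the orbit of $x_*$ meets $\intr\Ann$.
\end{lemma}

\begin{proof}
Choose finitely many transverse discs, with boundaries in $\intr M'$, whose interiors meet every orbit. For the solid tori outside $M'$ we use slightly enlarged meridian discs. Include one disc whose boundary passes through $x_*$. Since $\intr M'$ is connected, we can join the discs by transverse bands along arcs in $\intr M'$ that are nowhere tangent to $X$. This gives one immersed disc $D$.

The union of the orbits through $\mathcal B$ has measure zero. So after a small perturbation fixing $x_*$, a dense set of points of $\partial D$ have their entire orbits in $M^\circ$. Cut $\partial D$ at such points into arcs, each of which is carried into $M^\circ$ by some $\phi^t$. By interpolating steeply between these times near the cut points, we get a function $\tau$ on $\partial D$ with $\phi^{\tau(z)}(z)\in M^\circ$.

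Extend $\tau$ over $D$, and replace $D$ by $z\mapsto\phi^{\tau(z)}(z)$. This is again a transverse immersion, and it meets the same orbits. Perturb it so that $\partial D$ is embedded and still meets the orbit of $x_*$. Then enlarge it slightly, and let $\Ann$ be a thin collar containing this curve in its interior.
\end{proof}

Let $\Sigma$ be an embedded transverse surface, consisting of $\Ann$ and finitely many closed discs, whose interior meets every orbit. Let $\Sigma^+$ be a slight enlargement of $\Sigma$. These choices are independent of $s$.

\subsection{Two closed orbits}

Identify $\Ann$ with $S^1\times[0,1]$, and divide it into $k$ circular rows of $k$ equal cells. Here $k=\lceil1/(\kappa's)\rceil$, where $\kappa'$ is a small constant chosen below.

Take $\mathcal C_n$ with $n$ large, and discard the curves that miss $\Ann$. Let $P$ be the set of intersections of the remaining curves with $\Ann$, counted with multiplicity. Then
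\begin{equation} \label{eq:counts}
\begin{aligned}
&\text{each cell contains at least $n_0=\lceil cns^2\rceil$ points of $P$,}\\
&\text{each ball of radius $O(s)$ in $\Sigma$ is crossed $O(ns^2)$ times,}
\end{aligned}
\end{equation}
where $c>0$ is independent of $s$ and $n$. For the first statement, apply weak convergence and Proposition \ref{prop:exchange}(3) to a flow box of height $s$ over the middle of a cell. For the second, apply weak convergence and Proposition \ref{prop:exchange}(4) to a flow box of height $s$ over a slightly larger ball.

\begin{constr}
The set $P$ cuts the curves into \emph{arcs}. Let $\tau:P\to P$ send the starting point of each arc to its endpoint. A \emph{circuit} is a cyclic word of arcs in which each arc ends within five cells of the start of the next. We join consecutive arcs by straight segments in $\Ann$, called \emph{jumps}.

Choose $n_0$ points of $P$ in each cell. Let $\pi_0$ send these bijectively to the chosen points of the next cell in the same row, in the direction of $\partial D$. Let $\pi_0$ fix all other points.

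We now make $\pi_0\tau$ and $\tau$ cyclic by the device of Lax and Alpern \cite{Lax71,AP00}. List $P$ as $z_1,z_2,\dots$ so that consecutive points lie in equal or adjacent cells. Run through the transpositions $(z_1\,z_2),(z_3\,z_4),\dots$ and then $(z_2\,z_3),(z_4\,z_5),\dots$. Compose with a transposition exactly when its two points lie in different cycles of the current permutation. Each such step merges two cycles.

We obtain permutations $\pi_\pm$ such that $\pi_+\pi_0\tau$ and $\pi_-\tau$ are cyclic. Each $\pi_\pm$ is a product of two involutions, and each involution moves points by at most one cell. The two cyclic permutations define circuits $C_+$ and $C_-$, each of which uses every arc once.

Next we insert the marked point. By recurrence, a segment $\sigma_*$ of the orbit of $x_*$, independent of $s$, runs from a point $x_-\in\intr\Ann$ through $x_*$ to a point $x_+\in\intr\Ann$. We allow $\sigma_*$ as an additional arc. Write $C_\pm$ as words that begin with the same arc, starting in the cell of $x_-$. Let $E$ be $\sigma_*$ followed by a terminal subword of $C_-$ that starts in the cell of $x_+$. Define the circuits
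\[
\sigma_+=E\,E\,C_+C_+C_+,\qquad\sigma_-=E\,C_-E\,C_-C_- .
\]
They use each arc the same number of times, and at most five times.
\end{constr}

Each jump has length at most a fixed multiple of $\kappa's$. Spread the jumps over a fixed thin flow box around $\Ann$ in $M^\circ$. If $\kappa'$ is small enough, this turns $\sigma_\pm$ into closed pseudo-orbits of slope at most $\kappa s$ that miss $Z$. Let $\gamma_\pm$ be the closed $Y$-orbits given by Proposition \ref{prop:shadow}.

\begin{lemma}
The orbits $\gamma_+$ and $\gamma_-$ are distinct, and each is traversed once.
\end{lemma}

\begin{proof}
Each $\sigma_\pm$ meets $B_w$ exactly twice, both times at $x_*$. By Proposition \ref{prop:shadow}(3), each loop $\gamma_\pm$ meets $B_2$ exactly twice.

Let $T_C$ be the common length of $C_\pm$, which tends to infinity with $n$. Let $T_E\le T_C+O(1)$ be the length of $E$. Up to $O(sT_C)$, the two intersections cut $\gamma_+$ into arcs of lengths $T_E$ and $T_E+3T_C$. They cut $\gamma_-$ into arcs of lengths $T_E+T_C$ and $T_E+2T_C$. So the four lengths are distinct. This excludes both a multiple cover and the equality $\gamma_+=\gamma_-$.
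\end{proof}

\subsection{The broken chain}

\begin{prop} \label{prop:fibered}
For small $s$ and large $n$, $(\gamma_+,\gamma_-)$ is a fibered pair for $Y$.
\end{prop}

\begin{proof}
Cut the arcs further at their intersections with $\Sigma$, and call the pieces \emph{strands}. They have length $O(1)$. Match each occurrence of a strand in $\sigma_+$ with an occurrence of the same strand in $\sigma_-$. Sums below run over these matched occurrences $\alpha$. Write $o(\alpha)$ and $t(\alpha)$ for the initial and terminal points of $\alpha$.

The strand $\alpha$ is shadowed by segments $\alpha^\pm$ of $\gamma_\pm$. Their ends lie on $\Sigma^+$, within $O(s)$ of the ends of $\alpha$, and $\gamma_\pm=\sum\alpha^\pm$. Let $e_\alpha$ be the straight segment in $\Sigma^+$ from the start of $\alpha^-$ to the start of $\alpha^+$. Flow it by $Y$ to a curve $e'_\alpha$ joining their endpoints. This sweeps out a ribbon $R_\alpha$, and
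\begin{equation} \label{eq:ribbons}
\gamma_+-\gamma_--\sum\partial R_\alpha=\sum(e'_\alpha-e_\alpha).
\end{equation}

The curve $e'_\alpha$ has diameter $O(s)$, and it subtends a signed angle $O(1)$ at every nearby point not on it. To see the second fact, use flow box coordinates for $X$ along $\alpha$. In these coordinates $Y$ is a time-dependent planar vector field with Lipschitz constant $O(1)$. So the vector between any two trajectories turns at a bounded rate. The straight segment $e_\alpha$ subtends an angle of at most $\pi$, and the claim follows.

Call a closed curve in $\Sigma^+$ a \emph{small loop} if it has diameter $O(s)$ and winding numbers $O(1)$. For 1-chains in $\Sigma^+$, write $c_1\equiv c_2$ if $c_1-c_2$ is a sum of small loops, with $O(1)$ loops assigned to each end of a strand and lying within $O(s)$ of that end. By \eqref{eq:counts}, $c_1-c_2$ then bounds a 2-chain in $\Sigma^+$ of multiplicity $O(ns^2)$.

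For an end $v$ of a strand, let $d^\pm(v)$ be the straight segment from $v$ to the corresponding point of $\gamma_\pm$. Then
\[
e_\alpha\equiv d^+(o(\alpha))-d^-(o(\alpha)),\qquad e'_\alpha\equiv d^+(t(\alpha))-d^-(t(\alpha)).
\]
Suppose that $\alpha'$ follows $\alpha$ in $\sigma_\pm$. Then $d^\pm(t(\alpha))-d^\pm(o(\alpha'))$ differs by a small loop from the jump between them, which may be trivial. Let $J_\pm$ be the sum of the jumps of $\sigma_\pm$. Summing over the strands gives
\[
\sum(e'_\alpha-e_\alpha)\equiv J_+-J_- .
\]

We now compute the right side. The jumps inside the copies of $E$ cancel. The junctions between the five words of each $\sigma_\pm$ contribute the closing jumps of three copies of $C_\pm$, up to $O(1)$ small loops. Up to a small loop, each jump of $C_\pm$ splits into the steps made by the two involutions and, for $C_+$, the step made by $\pi_0$. The steps of an involution cancel in pairs. Up to a small loop, a nontrivial step of $\pi_0$ is the segment between the centers of two consecutive cells. Therefore
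\[
J_+-J_-\equiv3n_0\sum_{j=1}^k\partial D_j,
\]
where $D_j\subset D$ is the subdisc bounded by the core circle of the $j$th row. Note that $D_j\supset D\setminus\Ann$.

Combining this with \eqref{eq:ribbons}, we get a broken chain
\[
S=\sum R_\alpha+3n_0\sum_{j=1}^kD_j+S_0,\qquad\partial S=\gamma_+-\gamma_-,
\]
where $S_0$ lies in $\Sigma^+$ and has multiplicity $O(ns^2)$.

For small $s$, the field $Y$ is positively transverse to $D$ and $\Sigma^+$. There is $T$, independent of $s$, such that every $Y$-orbit segment of length $T$ meets $D\setminus\Ann$. Such a segment meets $\Sigma^+$ only $O(1)$ times. So almost every such segment has intersection number with $S$ at least
\[
3n_0k-O(ns^2)\ \ge\ ns^2\Big(\frac{3c}{\kappa's}-O(1)\Big).
\]
This is positive for small $s$, and Lemma \ref{lemma:criterion} applies.
\end{proof}

\subsection{Proofs of the main theorems}

\begin{thm} \label{thm:main}
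Let $(\omega,\lambda)$ be any framed Hamiltonian structure on $M$. There are arbitrarily $C^2$-small smooth functions $h$ with the following property. Every $C^1$ vector field sufficiently $C^1$-close to $X_h$ has a global surface of section with exactly two boundary components, one positive and one negative.
\end{thm}

\begin{proof}
Since $(\omega_{h_1})_{h_2}=\omega_{h_1+h_2}$, we may perturb in stages. First apply Proposition \ref{prop:KS}. Then Proposition \ref{prop:fibered} gives a perturbation of $C^2$-size less than $\epsilon$ that has a fibered pair.

Finally, add a $C^\infty$-small function that vanishes to first order along $\gamma_\pm$. This keeps them as orbits. We choose its Hessian so that neither linearized return map has eigenvalue $1$. The lifted vector field changes only slightly, so the pair is still fibered. Now apply Lemma \ref{lemma:open}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:volume}]
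Smooth volume-preserving fields are $C^1$-dense among the $C^1$ ones \cite{Zup79}. Let $X$ be smooth and nowhere vanishing, and suppose that it preserves the volume form $\Omega$. Put $\omega=\iota_X\Omega$, choose $\lambda$ with $\lambda(X)=1$, and take $h$ from Theorem \ref{thm:main}.

The field $X'$ with $\iota_{X'}\Omega=\omega_h$ is smooth, preserves $\Omega$, and is $C^1$-close to $X$. It is a positive multiple of $X_h$. So every field in a $C^1$-neighborhood of $X'$ has the required section.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:hamiltonian}]
For (1), fix $e\in\mathbb Q$. The smooth $H$ that have $e$ as a regular value are $C^2$-dense. By the coisotropic neighborhood theorem, each component $M$ of $H^{-1}(e)$ has a neighborhood in which the symplectic form is $\omega+d(u\lambda)$. By composing $H$ with a diffeomorphism $C^2$-close to the identity, we can replace each $M$ by the graph of a function $h$ from Theorem \ref{thm:main}.

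The Hamiltonians that are $C^2$-close to the result have $C^2$-close level sets, carrying $C^1$-close vector fields. So the conclusion holds at energy $e$ for an open and dense set $\mathcal O_e\subset C^2(W)$. If $H\in\bigcap_{e\in\mathbb Q}\mathcal O_e$, then the conclusion holds on a neighborhood of each rational energy, since adding a small constant to $H$ is a $C^2$-small perturbation.

For (2), apply Theorem \ref{thm:main} to $(d\lambda,\lambda)$. The Reeb field of $(1+h)\lambda$ is a positive multiple of $X_h$, and $C^2$-close contact forms have $C^1$-close Reeb fields.
\end{proof}

\section{Discussion and further questions} \label{sec:questions}

\subsection{Higher regularity}

The third derivatives of our perturbation have size $1/s$. The next proposition shows that no $C^\infty$-small perturbation could give the same conclusion.

\begin{prop} \label{prop:KAM}
For every $k$, there is a contact form $\lambda$ on $T^3$ such that, for all $C^\infty$-small $h$, the Reeb flow of $(1+h)\lambda$ has no global surface of section with at most $k$ boundary components.
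\end{prop}

\begin{proof}
Take $\lambda=\cos(2\pi mz)\,dx-\sin(2\pi mz)\,dy$ with $m>k$. Its Reeb flow is linear on each torus $z=\mathrm{const}$, and the direction makes $m$ full turns. Within each turn, choose three tori with Diophantine directions whose convex hull contains $0$. By the twist theorem \cite{Mos62}, these tori persist for small $h$, with the same asymptotic directions. The outer tori of the triples bound $m$ disjoint invariant copies of $T^2\times[0,1]$.

If a section had at most $k$ boundary components, one of these copies would miss its boundary. Intersection with the section would define a class in $H^1(T^2\times[0,1])$ that is positive on all three directions. This is impossible.
\end{proof}

\begin{quest}
Does a $C^\infty$-generic nowhere vanishing volume-preserving vector field on a 3-manifold have a Birkhoff section?
\end{quest}

\subsection{Complexity}

Unlike the construction in \cite{Tsa22}, ours gives no bound on the genus. The constants $\kappa$ and $s$ and the integer $n$ all come from compactness arguments.

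\begin{quest}
Given $X$, how fast must the genus of a section with two boundary components grow as the allowed $C^1$-size of the perturbation tends to zero?
\end{quest}

\subsection{One boundary component}

Among Anosov flows, Marty's theorem says exactly when one boundary component is enough.

\begin{quest}
Which $C^1$-generic volume-preserving flows have a global surface of section with connected boundary?
\end{quest}

\end{document}
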